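\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ep}{\epsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\nn}{\mathfrak{n}}
\newtheorem{thm}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Proof}]}{\hfill$\Box$\end{trivlist}}
\newcommand{\step}[1]{\medskip\noindent{\it Step #1. }}
\numberwithin{equation}{section}
\begin{document}

\centerline{\bf INTEGRABILITY THRESHOLDS,}
\centerline{\bf MULTIPLIER IDEAL SHEAVES}
\centerline{\bf AND THE EXACT BLOW-UP OF THE DONALDSON HEAT FLOW}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The multiplier ideals of Kohn \cite{Ko} and Nadel \cite{Na} turn the breakdown of an estimate into a coherent sheaf. Siu proposed that such sheaves ought to record both where an estimate breaks down and by how much. Weinkove \cite{We} tested this idea on the Hermitian-Einstein problem. When the $C^0$ estimate for Donaldson's heat flow fails on an algebraic surface, the sections which become small form a destabilizing subsheaf, whose coherence comes from a complex Frobenius theorem.

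This paper concerns the quantitative half of Siu's proposal. We determine the evolving metric \emph{up to a bounded factor}, in every dimension and with no restriction on the singularities of the bubbling set. We do so for all bundles of rank two and for a class of bundles of arbitrary rank.

Let $E$ be a holomorphic vector bundle over a compact connected K\"ahler manifold $(X,\omega)$ of dimension $n\ge2$. Put $K_H=i\Lambda F_H$ and let $H_t$ solve
\begin{equation}\label{flow}
H_t^{-1}\partial_tH_t=-K_{H_t}.
\end{equation}
Up to a scalar factor and a rescaling of time this is the flow of \cite{D1}. It exists for all $t\ge 0$, and $|K_{H_t}|$ stays bounded. Let $0=E_0\subset\dots\subset E_l=E$ be a Harder-Narasimhan-Seshadri filtration, and put
$$Q_j=(E_j/E_{j-1})^{**},\qquad r_j=\operatorname{rank}Q_j,\qquad G=Q_1\oplus\dots\oplus Q_l.$$
Let $\mu_j$ be the Einstein constant of $Q_j$, which we call its slope. Let $Z$ be the analytic set where the $E_j$ fail to be subbundles.

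The limit of the connections is known. By the work of Daskalopoulos-Wentworth \cite{DW}, Jacob \cite{J2}, Sibley \cite{Sb} and Sibley-Wentworth \cite[Theorem 1.1]{SW}, they converge smoothly modulo gauge on $X\setminus Z$ to the Yang-Mills connection of $G$, and curvature concentrates exactly along $Z$.

The metrics are harder to describe. On curves, Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP1,HKKP2} expanded $\log H_t$ in $t,\log t,\log\log t,\dots$ with bounded error. The logarithmic terms are read off from the lattice of subbundles. They anticipated a description in higher dimensions outside a set of codimension two. Lam \cite{La} proved it for semistable bundles with $Z=\emptyset$, and expected the same answer in general, using the lattice of subsheaves modulo codimension two.

For $Z\neq\emptyset$ the answer involves further invariants. Assume that $G$ is locally free. This is automatic when the $Q_j$ have rank one, and it forces $Z$ to be empty or of pure codimension two \cite{SW}. In section 2 we define a partial order $\prec$ on the indices, which records the non-trivial extensions. For $i\prec j$ we define a meromorphic transition function $\gamma_{ij}$, a \emph{threshold} $p_{ij}\in\mathbf{Q}\cap(0,2]$ and a \emph{multiplicity} $m_{ij}\in\mathbf{Z}_{\ge0}$, related by
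$$\ep^2+\int\min(1,\ep|\gamma_{ij}|)^2\,d\nu\ \asymp\ \ep^{p_{ij}}|\log\ep|^{m_{ij}}\qquad(\ep\to0).$$
The measure $\nu$ has density comparable to $\operatorname{dist}(\cdot,Z)^{-2}$. These numbers are analogues of the log canonical threshold and its multiplicity. Once the filtration is given, they do not depend on $\omega$.

Let $a(t)\in\mathbf{R}^l$ minimize $\sum r_ja_j^2$ subject to
\begin{equation}\label{qp}
a_i-a_j\ge\frac{2}{p_{ij}}\,(\log t+m_{ij}\log\log t)\qquad(i\prec j,\ \mu_i=\mu_j).
\end{equation}
The minimizer is a homogeneous, rational, piecewise linear function of the right hand sides. So for large $t$,
$$a(t)=w\log t+w'\log\log t,\qquad w,w'\in\mathbf{Q}^l.$$
Call a pair \emph{active} if equality holds in (\ref{qp}) for all large $t$. There are Lagrange multipliers $f_{ij}\ge0$, supported on the active pairs, with
\begin{equation}\label{kkt}
\sum_j r_jw_j\theta_j=\sum_{i,j} f_{ij}(\theta_i-\theta_j)\qquad\text{for all }\theta\in\mathbf{R}^l.
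\end{equation}
We call $E$ \emph{nondegenerate} if they can be chosen so that the pairs with $f_{ij}>0$ form a connected graph on each set of indices of equal slope. This holds, for instance, if $\sum_{j\in J} r_jw_j\ne0$ for every nonempty proper subset $J$ of each such set.

\begin{thm}\label{main}
Suppose that $G$ is locally free, that $E$ is nondegenerate, and that either $l=2$ or the $Q_j$ are pairwise non-isomorphic. Then the filtration can be ordered so that the triples $(\mu_j,w_j,w'_j)$ are lexicographically non-increasing, and the following hold.
\begin{enumerate}
\item[(i)] In any smooth splitting of the filtration over $X\setminus Z$,
$$H_t\ \asymp\ \bigoplus_j e^{-\mu_jt}\,t^{-w_j}(\log t)^{-w_j'}\,H_{Q_j}\qquad(t\to\infty),$$
uniformly on compact sets, where $H_{Q_j}$ is a Hermitian-Einstein metric.
\item[(ii)] Given real $\mu,b,b'$, consider the multiplier ideal sheaf of holomorphic germs $s$ such that $\int|s|^2_{H_t}=O(e^{-\mu t}t^{-b}(\log t)^{-b'})$ over some neighbourhood. On all of $X$ it equals $E_j$, where $j$ is the number of indices whose triple is at least $(\mu,b,b')$.
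\end{enumerate}
\end{thm}

In rank two this gives a complete answer. The polystable case is classical. For an unstable bundle, Theorem \ref{main} gives $H_t\asymp e^{-\mu_1t}H_{Q_1}\oplus e^{-\mu_2t}H_{Q_2}$. The remaining case is the following, where $h_t=H_0^{-1}H_t$.

\begin{thm}\label{ranktwo}
Let $E$ have rank two and slope $\mu$, and suppose it is semistable but not polystable. Put $(p,m)=(p_{12},m_{12})$ and $R(t)=(t\log^mt)^{1/p}$. Then
$$e^{\mu t}H_t\asymp R(t)^{-1}H_{Q_1}\oplus R(t)H_{Q_2}$$
on compact subsets of $X\setminus Z$, and $e^{\mu t}\sup_X\Tr h_t\asymp R(t)$. If $Z=\emptyset$ then $(p,m)=(2,0)$. Otherwise $p\le1$.
\end{thm}

Here the lattice of subsheaves predicts $R(t)=t^{1/2}$, so the expectation in \cite{La} fails whenever $Z\ne\emptyset$. In dimension three and higher, one singular point of $Z$ can dictate the rate, and the logarithmic factor does occur.

\begin{thm}\label{examples}
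For each $n\ge3$ and $d\ge2$ there is a projective $n$-fold with a bundle $0\to\mathcal{O}\to E\to\mathcal{I}_Z\to0$, where $Z$ is reduced and smooth away from one point, such that for every K\"ahler form and every initial metric
$$\sup_X\Tr h_t\ \asymp\ \begin{cases}t&\text{if }d<n-1,\\ t\log t&\text{if }d=n-1,\\ t^{d/(n-1)}&\text{if }d>n-1.\end{cases}$$
\end{thm}

We do not settle the general problem in higher rank. Singular $G$, repeated factors when $l>2$, and degenerate bundles are not treated. The degenerate case is where further iterated logarithms appear in \cite{HKKP1}.

The proof does not require a description of the bubbles. We integrate the $\dbar$ operator of $E$ along discs, as in the one-variable step of the complex Frobenius theorem of \cite{We}. The functions $\gamma_{ij}$ compare the results for two discs through the same point. We show that they give upper and lower bounds for Donaldson's functional which agree up to constants. The distance from $H_t$ to the model is then controlled by convexity, a familiar device for moment map flows (see \cite{CS}). The minimization (\ref{qp}) is modelled on that of \cite{HKKP1}, in which all the required gaps are equal.

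Section 2 defines the thresholds, and section 3 contains the estimates for Donaldson's functional. Theorem \ref{main} is proved in section 4, and Theorems \ref{ranktwo} and \ref{examples} in section 5.

\bigskip\noindent{\it Notation}\bigskip

From now on $G$ is locally free and $X$ has volume one. We write $A\asymp B$ for $C^{-1}B\le A\le CB$. The bundle $G$ carries the sum of the metrics $H_{Q_j}$, which exist by \cite{D1,UY}. Put $\langle a,b\rangle=\sum r_ja_jb_j$, $X^\circ=X\setminus Z$ and $\delta=\min(\frac12,\operatorname{dist}(\cdot,Z))$. Lelong's density bounds for $Z$ give
\begin{equation}\label{tube}
\operatorname{Vol}\big(B(x,r)\cap\{\delta\le s\}\big)\le Cs^4r^{2n-4}\qquad(s\le r).
\end{equation}
A \emph{splitting} is a smooth isomorphism $\sigma:G\to E$ over $X^\circ$ which maps $Q_j$ into $E_j$ and induces the identity on each quotient. Endomorphisms of $G$ are written in blocks $A_{ij}\in\Hom(Q_j,Q_i)$. For $y\in\mathbf{R}^l$ put
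$$\ep_{ij}(y)=e^{(y_i-y_j)/2},\qquad|A|_y^2=\sum\ep_{ij}(y)^2|A_{ij}|^2.$$

\section{Frames along discs}

A splitting $\sigma_0$ identifies $\dbar_E$ with $\dbar+\alpha$, where $\alpha$ is strictly upper triangular. If $\alpha_{ij}=\dbar\phi$, then replacing $\sigma_0$ by $\sigma_0(I-\phi)$ removes this block and alters only blocks further from the diagonal. So we may fix $\sigma_0$ such that
\begin{equation}\label{gauge}
\text{each $\alpha_{ij}$ is either zero or not $\dbar$-exact on $X^\circ$.}
\end{equation}
Let $\prec$ be the transitive relation generated by the pairs with $\alpha_{ij}\neq0$ or $\mu_i>\mu_j$. Then $\nn=\bigoplus_{i\prec j}\Hom(Q_j,Q_i)$ is a bundle of nilpotent algebras.

A \emph{frame} is a local holomorphic isomorphism $\tau:G\to E$ with $\sigma_0^{-1}\tau\in I+\nn$. Frames exist over any Stein manifold mapping to $X^\circ$. Indeed, if $\alpha$ has values in $\nn^k$ then it is $\dbar$-closed modulo $\nn^{k+1}$, and solving a $\dbar$ equation moves it into $\nn^{k+1}$.

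Around each point of $X$ choose coordinates $z=(z_1,z')$, and trivializations of $E$ and the $Q_j$, on a neighbourhood of $P=\{|z_1|\le3,\ |z'|\le10\}$. We can arrange that the ring $P\cap\{|z_1|\ge\frac14\}$ misses $Z$. Fix a frame $\tau_0$ near this ring. Keep finitely many charts whose cores $\{|z_1|<\frac1{16},\ |z'|<\frac12\}$ cover $X$, and let $X_*\subset X^\circ$ be the union of their rings. In each chart consider the discs
$$\ell_{x,v}(\zeta)=(\zeta,\ x'+(\zeta-x_1)v),\qquad|\zeta|\le3,$$
with parameters $|x_1|<\frac18$, $|x'|<1$ and $v\in\mathbf{C}^{n-1}$, $|v|<2$.

We use Birkhoff factorization in its elementary unipotent form. A holomorphic unipotent triangular matrix $g$ on an annulus is uniquely a product $g_-g_+$ of such matrices, with $g_+$ holomorphic inside, $g_-$ holomorphic outside, and $g_-(\infty)=I$. Solving block by block, one obtains $g_\pm-I$ from $g-I$ by finitely many sums, products and Laurent projections.

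\begin{lemma}\label{frames}
Along a disc which misses $Z$ there is a unique holomorphic isomorphism $\tau:G\to E$ such that $\tau_0^{-1}\tau$ extends to an invertible holomorphic matrix on $\frac14<|\zeta|\le\infty$ with value $I$ at $\infty$. It is a frame. Its value $\tau(x,v)$ at the point $x$ is holomorphic in $(x,v)$, and extends meromorphically to a neighbourhood of the closed parameter domain.
\end{lemma}

\begin{proof}
Uniqueness is Liouville's theorem. Given any holomorphic splitting $\tau'$ along the disc, factor $\tau_0^{-1}\tau'=g_-g_+$ and take $\tau=\tau'g_+^{-1}$. If $\tau'$ is a frame, so is $\tau$.

The parameters whose discs meet $Z$ form a proper analytic subset of a slightly larger domain. Let $\vartheta(x,v)$ be a holomorphic function vanishing there, and nonzero at any prescribed other parameter. The map $\mathcal{H}om(Q_j,E_j)\to\mathcal{E}nd(Q_j)$ is onto outside $Z$. Pull it back to the space of $(\zeta,x,v)$. By the Nullstellensatz and Theorem B, $\vartheta^NI$ lifts for some $N$. So we may take $\tau'$ with $\vartheta^N\tau'$ holomorphic in all variables. Laurent projections commute with multiplication by $\vartheta$, and the last assertion follows.
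\end{proof}

Let $\delta_P$ be the Euclidean distance to $Z\cap P$, or $1$ if this set is empty. It is comparable to $\delta$ on our discs. For a small $c_0>0$, let $T$ be the set of $(x,v)$, in any of the charts, such that
\begin{equation}\label{nontang}
\delta_P(\ell_{x,v}(\zeta))>c_0\big(\delta_P(x)+|\zeta-x_1|\big)\qquad\text{for }|\zeta|\le3.
\end{equation}

\begin{lemma}\label{enough}
If $c_0$ is small, then for every $x\in X^\circ$ there are a chart and a direction $v$ with $B(x,c_0\delta(x))\times B(v,c_0)\subset T$.
\end{lemma}

\begin{proof}
Take a chart whose core contains $x$. The directions whose discs meet $Z$ form a set of real dimension at most $2n-4$ in $\mathbf{C}^{n-1}$. As $x$ varies these sets form a bounded subanalytic family, so their $s$-neighbourhoods have volume $O(s)$ uniformly \cite{YC}. Hence some $v$ with $|v|\le1$ lies at a definite distance from the set. A cone of definite angle about $\ell_{x,v}$ then misses $Z\cap P$, so $\delta_P(\ell_{x,v}(\zeta))\ge c|\zeta-x_1|$. Also $\delta_P(\ell_{x,v}(\zeta))\ge\delta_P(x)-C|\zeta-x_1|$. Together these give (\ref{nontang}) with a definite constant, and the inequality survives the stated perturbations.
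\end{proof}

Let $Y$ be the set of $(x,v,v')$ with $(x,v)$ and $(x,v')$ in $T$, possibly in different charts. On $Y$ define
$$\gamma=\tau(x,v)^{-1}\tau(x,v')\in I+\nn_x,\qquad d\nu=\delta(x)^{-2}\,dV(x)\,dv\,dv',$$
$$N_{ij}(\ep)=\ep^2+\int_Y\min(1,\ep|\gamma_{ij}|)^2\,d\nu\qquad(i\prec j).$$
The measure $\nu$ is finite by (\ref{tube}).

\begin{lemma}\label{tame}
There are $p_{ij}\in\mathbf{Q}\cap(0,2]$ and $m_{ij}\in\mathbf{Z}_{\ge 0}$ such that $N_{ij}(\ep)\asymp\ep^{p_{ij}}|\log\ep|^{m_{ij}}$ for $0<\ep\le\frac12$. Moreover $|\tau(x,v)^{\pm1}|\le C\delta(x)^{-C}$ on $T$.
\end{lemma}

\begin{proof}
Replace the norms, $\delta$ and $dV$ by their Euclidean versions. The domain and the integrand become globally subanalytic. By the theorem of Comte, Lion and Rolin \cite{CLR} (see also \cite[Theorem 1.3]{CM}), such an integral is a polynomial in subanalytic functions of $\ep$ and their logarithms. Puiseux expansion gives a leading term $c\,\ep^p|\log\ep|^m$. Since $\ep^2\le N_{ij}(\ep)\to0$, we have $0<p\le2$.

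For the second claim, the supremum of $|\tau^{\pm1}|$ over $T\cap\{\delta_P(x)\ge s\}$ is finite by (\ref{nontang}). It is subanalytic in $s$, so it grows at most like a power of $1/s$.
\end{proof}

This defines the numbers used in (\ref{qp}). For $l>2$ we do not claim that each one is independent of the choices made. Theorem \ref{main} holds for any choices for which $E$ is nondegenerate, and shows that the resulting exponents are intrinsic.

If $i\prec j$, then $\mu_i>\mu_j$, or $\mu_i=\mu_j$ and $w_i>w_j$. Renumber the factors so that the triples $(\mu_j,w_j,w'_j)$ are non-increasing. Then $\nn$ is still upper triangular, so the subbundles $\sigma_0(Q_1\oplus\dots\oplus Q_j)$ are holomorphic on $X^\circ$. Their Pl\"ucker maps extend across $Z$, so they define a Harder-Narasimhan-Seshadri filtration. We use this filtration from now on. The frames and thresholds are unchanged.

\section{The Donaldson functional}

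A metric $H$ on $E|_{X^\circ}$ determines an orthogonal splitting $\sigma_H$. In this splitting write
$$H=\bigoplus H_{Q_j}e^{s_j},\qquad\dbar_E=\dbar+\beta.$$
For self-adjoint $s$ with eigenvalues $\lambda_a$, use a unitary eigenbasis to define
$$\Psi(s)=\sum_{a,b}\psi(\lambda_a-\lambda_b)|(\dbar s)_{ab}|^2,\qquad\psi(x)=\frac{e^x-x-1}{x^2}\ge\frac{c}{1+|x|}.$$
Put $e(H)=|\beta|_H^2+\sum_j\Psi(s_j)$ and
$$\En(H)=\int e(H),\qquad y_j(H)=\frac1{r_j}\int\Tr s_j,\qquad\M(H)=\En(H)+\langle\mu,y(H)\rangle.$$
If $H$ is smooth on $X$ then $|s_j|\le C|\log\delta|$, by Lemmas \ref{enough} and \ref{tame}.

Donaldson's formula for an extension \cite{D1} and the formula of \cite{D2,Si} for his functional show that the Lagrangian $e+\sum\mu_j\Tr s_j$ has Euler-Lagrange operator $K_H$. This is a local statement on $X^\circ$. The next lemma shows that $Z$ contributes nothing (compare \cite{J1}).

\begin{lemma}\label{convex}
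Let $H$ be smooth on $X$. Let $H'=He^\xi$ be smooth on $X^\circ$, with $|\xi|\le C|\log\delta|$ and $\En(H')<\infty$. Then $\En(H)<\infty$ and
$$\M(H')\ge\M(H)+\int\Tr(K_H\xi).$$
\end{lemma}

\begin{proof}
Along the path $He^{r\xi}$, $0\le r\le1$, we have pointwise
\begin{align*}
\partial_r\Big(e+\sum\mu_j\Tr s_j\Big)&=\Tr(K\xi)+\operatorname{div}V,& |V|&\le C|\xi|\,e^{1/2},\\
\partial_r\Tr(K\xi)&=|\dbar\xi|^2+\operatorname{div}V',&|V'|&\le C|\xi|\,|\dbar\xi|.
\end{align*}
Only the bound on $V$ needs comment. The field $V$ is the derivative of $e$ with respect to the first derivatives of the metric, in the direction $\xi$. The term $|\beta|^2$ contributes $O(|\beta||\xi|)$. For $\Psi(s_j)$, the entries of $\partial_rs_j$ are those of $\xi_{jj}$ multiplied by $x/(2\sinh\frac x2)$, where $x=\lambda_a-\lambda_b$. The bound follows from $x^2\psi(x)\le4\sinh^2\frac x2$ and Cauchy-Schwarz.

By (\ref{tube}) there are cut-off functions $\chi\uparrow1$, compactly supported in $X^\circ$, with $\eta^2:=\int|\nabla\chi|^2\log^2\delta\to0$. Put $m(r)=\int\chi^2(e+\sum\mu_j\Tr s_j)$. The two identities give
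$$m'(r)\ge\int\chi^2\Tr(K_H\xi)-C\eta^2-C\eta\,(m(r)+C)^{1/2}.$$
Since $m(1)$ is bounded, $m$ is bounded on $[0,1]$ independently of $\chi$. Integrate and let $\eta\to0$.
\end{proof}

We now construct metrics of small energy. Put $N(y)=\sum_{i\prec j}N_{ij}(\ep_{ij}(y))$.

\begin{proposition}\label{upper}
There is a splitting $\sigma$, with $|\sigma^{\pm1}|\le C\delta^{-C}$, which has the following property. Let $H^y$ be the metric equal to $\bigoplus e^{y_j}H_{Q_j}$ in this splitting. If $\ep_{ij}(y)\le\frac12$ for all $i\prec j$, then there is a smooth function $u$ on $X^\circ$, with $0\le u\le C|\log\delta|$, such that $\tilde H^y=\bigoplus e^{y_j+ju}H_{Q_j}$ satisfies
$$\En(\tilde H^y)+\int u\le CN(y),\qquad|K_{\tilde H^y}|\le C\delta^{-2}|\log\delta|.$$
The constants do not depend on $y$.
\end{proposition}

\begin{proof}
Take a Whitney cover of $X^\circ$ by balls $B$ of radius $c_1\delta_B$, where $\delta_B$ is the value of $\delta$ at the centre and $c_1\ll c_0$. We require that the balls $\frac12B$ cover and that the balls $10B$ have bounded overlap. Let $\chi_B$ be a subordinate partition of unity with $|\nabla^k\chi_B|\le C_k\delta^{-k}$. By Lemma \ref{enough}, choose $v_B$ with $10B\times B(v_B,c_0)\subset T$. Put
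$$\tau_B=\tau(\cdot,v_B),\qquad\sigma=\sum\chi_B\tau_B,\qquad\Gamma_B=\max_{B'\cap B\ne\emptyset}\ \sup_{2B}|\tau_B^{-1}\tau_{B'}-I|_y.$$
Lemma \ref{tame} gives the bound on $\sigma^{\pm1}$, and $\Gamma_B\le C\delta_B^{-C}$.

Fix $0<q<\min p_{ij}$ and let $\Phi(s)=\min(s^2,s^q)$. We claim that
\begin{equation}\label{whitney}
\sum_B\delta_B^{2n-2}\,\Phi(\Gamma_B)\le CN(y).
\end{equation}
In local trivializations $|\gamma_{ij}|^q$ is plurisubharmonic, and $\Phi(s)$ is comparable to a convex increasing function of $s^q$. Apply the mean value inequality and Jensen's inequality on $4B\times B(v_B,c_0)\times B(v_{B'},c_0)$, whose $\nu$-measure is comparable to $\delta_B^{2n-2}$. This bounds the left side of (\ref{whitney}) by $C\sum\int_Y\Phi(\ep_{ij}|\gamma_{ij}|)\,d\nu$. Now
$$\Phi(s)\le C\sum_{k\ge0}2^{kq}\min(1,2^{-k}s)^2,\qquad\sum_{k\ge0}2^{kq}N_{ij}(2^{-k}\ep)\le CN_{ij}(\ep),$$
the second by Lemma \ref{tame}. This proves (\ref{whitney}).

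Let $u=\sum\tilde\chi_B\log(1+\Gamma_B^2)$, where $\tilde\chi_B$ is a standard cut-off equal to $1$ on $B$ and supported in $2B$. Put $\tilde y_j=y_j+ju$. On $B$ we have $\sigma=\tau_B(I+S)$, with $S\in\nn$ and $|\nabla^kS|_y\le C_k\delta^{-k}\Gamma_B$. For $A\in\nn$ we have there
$$|A|_{\tilde y}\le e^{-u/2}|A|_y\le(1+\Gamma_B^2)^{-1/2}|A|_y.$$
So $S$ and $(I+S)^{-1}$ are bounded in the norm $|\cdot|_{\tilde y}$, and $\beta=(I+S)^{-1}\dbar S$ satisfies
$$|\beta|_{\tilde y}\le C\delta^{-1}\min(1,\Gamma_B),\qquad|\nabla\beta|_{\tilde y}\le C\delta^{-2}.$$
We have $e(\tilde H^y)\le C|\nabla u|^2+|\beta|^2_{\tilde y}$. Both $\log(1+s^2)$ and its square are at most $C\Phi(s)$, so the first estimate follows from (\ref{whitney}). The second follows from the bounds on $\beta$ and from $|\nabla^ku|\le C_k\delta^{-k}|\log\delta|$.
\end{proof}

In particular, by Lemma \ref{convex}, $\M$ is finite on smooth metrics and has gradient $K_H$. For the matching lower bound we need a linear estimate.

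\begin{lemma}\label{linear}
Let $i<j$ and $F=\Hom(Q_j,Q_i)$. For each compact $X_1\subset X^\circ$ there are a compact $X_2\subset X^\circ$ and a constant $C$ such that
$$|\lambda|+\inf_{\phi_0\in H^0(X,F)}\|\phi-\phi_0\|_{L^2(X_1)}\le C\|\dbar\phi+\lambda\alpha_{ij}\|_{L^2(X_2)}$$
for all smooth sections $\phi$ over $X^\circ$ and all $\lambda\in\mathbf{C}$. If $\alpha_{ij}=0$ we allow only $\lambda=0$.
\end{lemma}

\begin{proof}
We may assume $X_*\subset X_1$. If the lemma fails, there is a sequence $(\phi,\lambda)$ for which the left side is $1$, $\phi$ is orthogonal to $H^0(X,F)$ in $L^2(X_1)$, and $\dbar\phi+\lambda\alpha_{ij}\to0$ in $L^2_{loc}(X^\circ)$.

Every point of $X^\circ$ has a neighbourhood swept out by parallel discs which miss $Z$ and whose outer annuli lie in $X_*$. By the Cauchy-Pompeiu formula, $\phi$ is bounded in $L^2_{loc}$, and hence in $W^{1,2}_{loc}$. A subsequence converges in $L^2_{loc}$ to a solution of $\dbar\phi=-\lambda\alpha_{ij}$. By (\ref{gauge}), $\lambda=0$. Then $\phi$ is holomorphic and extends across $Z$, so it vanishes by orthogonality. This contradicts the normalization.
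\end{proof}

\begin{proposition}\label{lower}
Suppose that $l=2$ or that the $Q_j$ are pairwise non-isomorphic. There are $\varepsilon_0,C>0$ such that, whenever $H=H_t$ satisfies $\En(H)\le\varepsilon_0$,
$$N_{ij}\big(\ep_{ij}(y(H))\big)\le C\,\En(H)\qquad(i\prec j,\ \mu_i=\mu_j).$$
\end{proposition}

\begin{proof}
Write $\En=\En(H)$, $y=y(H)$, $s_j^0=s_j-y_jI$ and $U=\sum|s_j^0|$. Limits in this proof are taken as $\En\to0$, uniformly in $t$.

\step1 We show that $U\to0$ in $L^2$. The diagonal terms of $\Psi$ give
$$|\nabla U|^2+|\nabla\Tr s_j|^2\le Ce(H).$$
The set $Z$ is removable for $W^{1,2}$, so $\Tr s_j^0\to0$ in $L^2$. The divided differences of $\tanh$ at points a distance $x$ apart are $O(1/(1+x))$. Hence $|\dbar\tanh s_j^0|^2\le Ce(H)$. Since $Q_j$ is simple, $\tanh s_j^0$ is within $C\En^{1/2}$ of a constant scalar in $L^2$. This scalar tends to zero because $\Tr s_j^0$ does. So $U\to0$ in measure, and in $L^2$ by the Poincar\'e inequality.

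\step2 We show that $U\to0$ uniformly, and that $|\beta|_H\le C$, on each compact subset of $X^\circ$. The filtration defines holomorphic maps
$$\phi_j:\det Q_1\otimes\dots\otimes\det Q_{j-1}\otimes Q_j\to\textstyle\bigwedge^{r_1+\dots+r_{j-1}+1}E$$
on all of $X$. Scale them by constants so that $\phi_j^*\phi_j=\exp(\sum_{i<j}\Tr s_i^0)\,e^{s_j^0}$. Since $K_H$ is bounded, $\Delta\log|\phi_j|\ge-C$. With Step 1 this gives $|\phi_j|\le C$.

The connections converge smoothly modulo gauge on $X^\circ$ \cite{SW}, so $\nabla\phi_j$ is bounded on compact sets. Therefore $\phi_j^*\phi_j\to I$ uniformly there, and $U\to0$. The subbundle $E_j$ is spanned by the contractions of the image of $\phi_j$, so the bound on $\nabla\phi_j$ also bounds $\beta$.

\step3 Fix a slope. For the rest of the proof, restrict all triangular matrices to the diagonal block belonging to this slope. This respects products and Birkhoff factorization. Write $\hat A_{ij}=\ep_{ij}(y)A_{ij}$, so that $|\hat\beta|\le e^U|\beta|_H$. Let $k=\sigma_0^{-1}\sigma_H$. We claim that for each compact $X_1\subset X^\circ$ and small $\En$,
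\begin{equation}\label{outer}
\|\hat k-I\|_{L^2(X_1)}\le C\En^{1/2},\qquad\ep_{ij}(y)\le C\En^{1/2}\quad(i\prec j).
\end{equation}
The equation $\dbar k+\alpha k=k\beta$ reads
$$\dbar\hat k_{ij}+\ep_{ij}\alpha_{ij}=\hat\beta_{ij}+\sum_{i<m<j}\big(\hat k_{im}\hat\beta_{mj}-\ep_{im}\alpha_{im}\hat k_{mj}\big).$$
We use induction on $j-i$. By Step 2 and the inductive hypothesis, the right side is $O(\En^{1/2})$ in $L^2$ on any given compact set. If the factors are non-isomorphic then $H^0(X,\Hom(Q_j,Q_i))=0$. So Lemma \ref{linear} bounds $\hat k_{ij}$, and also bounds $\ep_{ij}$ when $\alpha_{ij}\ne0$. The other pairs $i\prec j$ follow from $\ep_{ij}=\ep_{im}\ep_{mj}$.

If $l=2$ and $Q_1\cong Q_2$, Lemma \ref{linear} bounds $\hat k_{12}$ up to a constant homomorphism. We remove that constant by pulling back $H$ by the corresponding unipotent automorphism of $E$, which changes neither $\beta$ nor the $s_j$.

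\step4 Fix $(x,v)\in T$ and restrict everything to the disc $|\zeta-x_1|\le2$ in $\ell_{x,v}$. For $i\ge0$ let $A_i=\{2^{-i-1}\le|\zeta-x_1|\le2^{1-i}\}$, so that $A_0$ lies in $X_*$. Put
$$\rho_i^2=\int_{A_i}e(H),\qquad\rho(x,v)=\sum_i\rho_i+\|\hat k-I\|_{L^2(A_0)}+\En^{1/2}.$$
We claim that
\begin{equation}\label{online}
\rho(x,v)\le1\quad\Longrightarrow\quad|\sigma_H(x)^{-1}\tau(x,v)-I|_y\le C\rho(x,v).
\end{equation}

Let $\|\cdot\|_{p,i}$ be the $L^p$ norm for the normalized area of $A_i$. We have $U\le1$ on $A_0$, and the means of $U$ on $A_i$ and $A_{i+1}$ differ by at most $C(\rho_i+\rho_{i+1})$. So all these means are bounded. Trudinger's inequality gives $\|e^U\|_{q,i}\le C_q$ for all finite $q$. Hence
$$2^{-i}\|\hat\beta\|_{p,i}\le C_p\,\rho_i\qquad(p<2).$$
Let $\mathcal{C}$ be the Cauchy transform on the disc. For $1<p<2$ and $\frac1q=\frac1p-\frac12$,
$$|\mathcal{C}\phi(x_1)|+\sup_i\|\mathcal{C}\phi\|_{q,i}\le C_p\sum_i2^{-i}\|\phi\|_{p,i}.$$
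Here the Hardy-Littlewood-Sobolev inequality handles neighbouring annuli, and the size of the kernel handles the others.

Define $f_0=I$ and $f_{m+1}=-\mathcal{C}(\hat\beta f_m)$. By nilpotence $f=\sum f_m$ is a finite sum, and it solves $\dbar f+\hat\beta f=0$. The last two estimates and H\"older's inequality give, by induction on $m$,
$$|f(x_1)-I|+\|f-I\|_{L^2(A_0)}\le C\rho.$$

On $A_0$ the matrix $g=\widehat{\tau_0^{-1}\sigma_0}\cdot\hat k\cdot f$ is holomorphic and unipotent. Its first factor is $I+O(\En^{1/2})$, by (\ref{outer}) and because $\tau_0$ is a frame. So $\|g-I\|_{L^1(A_0)}\le C\rho$, and $g=I+O(\rho)$ uniformly near $|\zeta|=1$. Its Birkhoff factor therefore satisfies $g_+=I+O(\rho)$ on the unit disc. By the uniqueness in Lemma \ref{frames}, $\widehat{\sigma_H^{-1}\tau}=fg_+^{-1}$. Evaluating at $x_1$ proves (\ref{online}).

\step5 It follows that $\min(1,|\gamma-I|_y)\le C\rho(x,v)+C\rho(x,v')$ on $Y$. In view of (\ref{outer}), it remains to show that
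$$\int_T\rho^2\,\delta(x)^{-2}\,dV\,dv\le C\En.$$
The map $(\zeta,v)\mapsto\ell_{x,v}(\zeta)$ is injective for $\zeta\ne x_1$, with Jacobian $|\zeta-x_1|^{2n-2}$. This handles the term of $\rho$ involving $\hat k$, by (\ref{outer}) with $X_1=X_*$.

To handle $\sum\rho_i$, reindex it relative to $\delta(x)$. For $j\in\mathbf{Z}$, let $\rho^{(j)}=\rho_i$ if $r=2^{-i}$ lies in $[2^j\delta(x),2^{j+1}\delta(x))$, and let $\rho^{(j)}=0$ if there is no such $i$. By (\ref{nontang}),
$$\int(\rho^{(j)})^2\,dv\le Cr^{2-2n}\int e(H)(z)\,dV(z),$$
where the last integral is over the points $z$ with $|z-x|\le Cr$ and $\delta(z)\asymp\delta(x)+r$.

Now fix $z$ and $j$. The relevant points $x$ have $\delta(x)\asymp\delta(z)/(1+2^j)$, which determines $r$ up to a constant. By (\ref{tube}) they fill a volume at most $Cr^{2n}\min(1,2^{-4j})$. At these points $\delta(x)^{-2}r^{2-2n}\asymp2^{2j}r^{-2n}$. Therefore
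$$\int_T(\rho^{(j)})^2\,\delta(x)^{-2}\,dV\,dv\le C\,2^{-2|j|}\En.$$
Minkowski's inequality completes the proof.
\end{proof}

\section{The flow and its multiplier ideal sheaves}

This section proves Theorem \ref{main}. We start with a fact of linear algebra. For a self-adjoint $\eta$ and an orthogonal projection $\pi$, put
$$\Theta(\pi,\eta)=\log\det(\pi e^\eta\pi|_{\operatorname{im}\pi})-\Tr(\pi\eta).$$
Jensen's inequality in the top exterior power of $\operatorname{im}\pi$ gives $\Theta\ge0$.

\begin{lemma}\label{flag}
Let $V_1\subset\dots\subset V_k=V$ be a flag in a Hermitian vector space, with orthogonal projections $\pi_j$. Suppose that $\Theta(\pi_j,\eta)\le C$ for all $j$, and that the metrics induced by $e^\eta$ on the quotients $V_j/V_{j-1}$ are within a factor $C$ of the given ones. Then $|\eta|$ is bounded in terms of $C$ and $\dim V$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $|\eta|\to\infty$ and $\eta/|\eta|\to\bar\eta\ne0$. The hypotheses bound $\Tr(\pi_j\eta)$, so $\Tr(\pi_j\bar\eta)=0$. In any exterior power, a vector of bounded $e^\eta$-norm lies in the sum of the non-positive eigenspaces of $\bar\eta$.

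Suppose $V_{j-1}\subset\ker\bar\eta$, and apply this remark to $\det V_{j-1}\wedge v$ for $v\in V_j$. We find that $V_j$ lies in the sum of the non-positive eigenspaces. Since $\Tr(\pi_j\bar\eta)=0$, it lies in the kernel. By induction $\bar\eta=0$, a contradiction.
\end{proof}

For large $t$ put
$$y(t)=-\mu t-a(t),\qquad H_t=H^{y(t)}e^{\eta},\qquad D=\|\eta\|_{L^2},\qquad\theta=y(H_t)-y(t).$$
Write $\En=\En(H_t)$, and note that $|\theta|\le CD$. By (\ref{qp}) and Lemma \ref{tame},
\begin{equation}\label{model}
N(y(t))\le\frac Ct,\qquad N_{ij}\big(\ep_{ij}(y(t))\big)\ge\frac ct\quad\text{for active pairs}.
\end{equation}
Pairs of unequal slope contribute exponentially small terms to $N(y(t))$. Our aim is to bound $D$.

\step1 We show that $\En$ is non-increasing, and that the sum of $r_j\theta_j$ over each set of indices of equal slope is bounded. Let $\pi_j$ be the $H_t$-orthogonal projection onto $E_j$. The Chern-Weil formula for subsheaves gives
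\begin{equation}\label{cw}
-\frac d{dt}\sum_{i\le j}r_iy_i(H_t)=\int\Tr(\pi_jK)=\sum_{i\le j}r_i\mu_i+\|\dbar\pi_j\|^2.
\end{equation}
Let $\Pi=\sum\mu_j(\pi_j-\pi_{j-1})$ and $W=\sum_{j<l}(\mu_j-\mu_{j+1})\|\dbar\pi_j\|^2$. Then $\int\Tr(\Pi K)=\|\Pi\|^2+W$. Since $\frac d{dt}\M(H_t)=-\|K\|^2$, we get
$$\frac{d\En}{dt}=-\|K\|^2+\int\Tr(\Pi K)=-\|K-\Pi\|^2-W.$$
So $\En$ is non-increasing and $\int_0^\infty W\,dt<\infty$. By minimality, $\sum r_ja_j(t)=0$ over each set of indices of equal slope. The claim on $\theta$ now follows from (\ref{cw}), taken at the indices where the slope drops.

\step2 We derive a differential inequality for $D$. Let $\lambda=\mu+\dot a(t)$, whose entries are non-increasing for large $t$. Let $L=\sigma\operatorname{diag}(\lambda_j)\sigma^{-1}$. Then
$$\tfrac12\partial_t|\eta|^2=-\Tr(K\eta)+\Tr(L\eta).$$

Write $\tilde H^{y(t)}=H_te^{\xi}$. The space of metrics on a fibre has non-positive curvature, so the logarithm based at $H_t$ does not increase distances. Hence $|\xi+\eta|\le Cu$. As $K$ is bounded, Lemma \ref{convex}, Proposition \ref{upper} and (\ref{model}) give
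$$-\int\Tr(K\eta)\le\M(\tilde H^{y(t)})-\M(H_t)+C\int u\le-\langle\mu,\theta\rangle-\En+\frac Ct.$$

Let $\Theta_j$ be $\Theta(\pi,\eta)$ for the $H^{y(t)}$-orthogonal projection $\pi$ onto $E_j$. The logarithm of the determinant in $\Theta_j$ integrates to $\sum_{i\le j}r_i\theta_i$. Therefore
$$\int\Tr(L\eta)=\langle\lambda,\theta\rangle-\sum_{j<l}(\lambda_j-\lambda_{j+1})\int\Theta_j.$$
Let $\Theta_*$ be the sum of the $\Theta_j$ over the indices where the pair $(\mu_j,w_j)$ drops. At these indices $\lambda_j-\lambda_{j+1}\ge c/t$. Adding the two estimates,
\begin{equation}\label{evi}
\frac t2\frac{d}{dt}D^2\le\Big\langle w+\frac{w'}{\log t},\,\theta\Big\rangle-t\En-c\int\Theta_*+C.
\end{equation}

Since $|\theta|\le CD$, this gives $D=O(\log t)$ and then $\int^t\En=O(\log^2t)$. By Step 1, $\En\to0$. So Proposition \ref{lower} applies for all large $t$.

\step3 Let $M\ge0$ be the largest positive part of $\theta_i-\theta_j$ over the active pairs. For any pair,
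$$\ep_{ij}(y(H_t))=e^{(\theta_i-\theta_j)/2}\,\ep_{ij}(y(t)).$$
By Lemma \ref{tame}, $\ep^{-p_{ij}/2}N_{ij}(\ep)$ is comparable to an increasing function on $(0,\frac12]$. So Proposition \ref{lower} and (\ref{model}) give
$$t\En\ge ce^{cM}-C.$$
By (\ref{kkt}), nondegeneracy and Step 1,
$$\langle w,\theta\rangle\le CM-\sum f_{ij}|\theta_i-\theta_j|\le CM-c|\theta|+C.$$
For large $t$ the term $\langle w',\theta\rangle/\log t$ is absorbed, and (\ref{evi}) becomes
\begin{equation}\label{evi2}
\frac t2\frac d{dt}D^2\le C-c|\theta|-c\int\Theta_*.
\end{equation}

\step4 We show that if $|\eta|\le C$ on a subset of $X_*$ of half its volume, then
\begin{equation}\label{global}
|\eta|\le C'\log^2\delta\quad\text{on }X^\circ,
\end{equation}
with $C'$ independent of $t$. Put $\varphi=\log(\Tr e^\xi+\Tr e^{-\xi})$. The standard inequality for two metrics gives
$$\Delta\varphi\ge-C\big(|K_{H_t}|+|K_{\tilde H^{y(t)}}|\big)\ge-C\delta^{-2}|\log\delta|.$$
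For each fixed $t$ we have $\varphi=O(|\log\delta|)$, so by (\ref{tube}) this holds on $X$ in the sense of distributions. Thus $\Delta\varphi$ is a measure of uniformly bounded total variation, and $\varphi$ is at bounded $L^1$ distance from its mean. The hypothesis bounds this mean. Green's formula and (\ref{tube}) give $\varphi\le C\log^2\delta$. Then (\ref{global}) follows from $|\xi+\eta|\le Cu$.

\step5 Consider a large time at which $\frac d{dt}D^2\ge0$. By (\ref{evi2}), $|\theta|$ and $\int\Theta_*$ are bounded. We apply Lemma \ref{flag} to the flag of those $E_j$ at which $(\mu_j,w_j)$ drops.

Each quotient of this flag contains no pair $i\prec j$, so $\sigma$ and $\sigma_0$ induce the same splitting of it. The metrics induced on it by $H_t$ and $H^{y(t)}$ are therefore uniformly comparable wherever $U\le1$ and $|\hat k-I|\le1$, in the notation of Proposition \ref{lower}. These two conditions hold on all but a small part of $X_*$. (If $l=2$ each quotient is a single factor, and only $U$ matters.) So the lemma bounds $|\eta|$ on half of $X_*$, and Step 4 gives $D\le C$.

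Thus $D$ decreases whenever it exceeds a fixed constant, and so it is bounded. Consequently the hypothesis of Step 4 holds at all large times, and so does (\ref{global}). This proves (i) for the splitting $\sigma$. Any other splitting differs from $\sigma$ by a unipotent triangular matrix. This matrix is bounded on compact sets in the norm $|\cdot|_{y(t)}$, because $y_1(t)\le\dots\le y_l(t)$.

For (ii), let $s$ be a local holomorphic section of $E_j$. By (\ref{global}) and the bound on $\sigma^{-1}$,
$$\log|s|^2_{H_t}\le y_j(t)+C\log^2\delta$$
locally. Since $\Delta\log|s|^2_{H_t}\ge-C$, the mean value inequality gives $|s|^2_{H_t}\le Ce^{y_j(t)}$ locally, also at points of $Z$. If $s$ is not a section of $E_{j-1}$, then (i) gives $|s|^2_{H_t}\ge ce^{y_j(t)}$ on an open set. This proves (ii) and completes the proof of Theorem \ref{main}. The case $j=l$ also shows that
\begin{equation}\label{suph}
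\sup_X\Tr h_t\asymp e^{y_l(t)}.
\end{equation}

\section{Bundles of rank two}

Let $E$ be as in Theorem \ref{ranktwo}. Then $Q_1$ and $Q_2$ are line bundles, and $Z$ is the zero set of the inclusion $s:Q_1\to E$. If $\alpha_{12}$ were zero, Hartogs' theorem would give $E\cong G$. So $1\prec2$, and
$$a_1=-a_2=\frac1p(\log t+m\log\log t),\qquad f_{12}=\frac1p>0.$$
The asymptotics in Theorem \ref{ranktwo} now follow from Theorem \ref{main} and (\ref{suph}). If $Z=\emptyset$ then $\gamma$ is bounded, so $(p,m)=(2,0)$.

Suppose that $Z\ne\emptyset$, and write $s=(f,g)$ locally. Take $y$ with $\ep_{12}(y)=\ep$ in Proposition \ref{upper}. The form $\beta$ of the splitting $\sigma$ satisfies $\ep|\beta|\le C\delta^{-1}\Gamma_B$ on $B$. It differs by a $\dbar$-exact form from the Bochner-Martinelli form $\pm(\bar f\,d\bar g-\bar g\,d\bar f)/(|f|^2+|g|^2)^2$. Hence, if $\Sigma$ bounds a complex $2$-ball meeting $Z$ only at its centre,
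$$\Big|\int_\Sigma\beta\wedge df\wedge dg\Big|\ge4\pi^2.$$
Suppose that $|df\wedge dg|\le J$ on $\Sigma$, that $\Sigma$ has radius $(\ep/J)^{1/2}$, and that $\delta$ is comparable to this radius on $\Sigma$. Then $\Sigma$ must meet a Whitney ball with $\Gamma_B\ge c$.

Let such spheres fibre the boundary of a tube about a smooth piece $Z'$ of $Z$. Counting the balls obtained, we see that they contribute at least
\begin{equation}\label{bm}
c\,\operatorname{Vol}_{2n-4}(Z')\,\ep/J
\end{equation}
to the sum (\ref{whitney}). Taking $Z'$ and $J$ fixed gives $N_{12}(\ep)\ge c\ep$, that is, $p\le1$. This proves Theorem \ref{ranktwo}.

\medskip
We turn to Theorem \ref{examples}. Let $f,g$ be general forms of degree $d$ in $z_1,\dots,z_n$, and let $h$ be a general form of degree $d$ in $z_0,\dots,z_n$. Let $X$ be the blow-up of $\mathbf{CP}^n$ along the smooth locus $\{f=g=h=0\}$. Then $[h:f:g]$ is a morphism $X\to\mathbf{CP}^2$. Its fibre $Z$ over $o=[1:0:0]$ is isomorphic to the cone $\{f=g=0\}$, which is smooth away from its vertex.

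Serre's construction gives a locally free extension $0\to\mathcal{O}\to E'\to\mathcal{I}_o\to0$ on $\mathbf{CP}^2$. Its pull-back is an extension $0\to\mathcal{O}\to E\to\mathcal{I}_Z\to0$, which is semistable and not polystable for every K\"ahler form. We will show that
\begin{equation}\label{cone}
N_{12}(\ep)\asymp\sum_{r=2^{-k}\le1}r^{2n-2}\min(1,\ep r^{-2d}).
\end{equation}
Let $\varrho$ be the distance to the vertex. By homogeneity, $|s|\asymp\varrho^{d-1}\delta$ and $|\nabla s|\le C\varrho^{d-1}$.

For the lower bound, apply (\ref{bm}) to a piece of $Z$ in each shell $\varrho\asymp r$ with $r^{2d}\ge C\ep$, taking $J=Cr^{2d-2}$. The shell contributes $c\ep r^{2n-2-2d}$, and each Whitney ball is counted a bounded number of times. The remaining terms of (\ref{cone}) form a geometric series, which is bounded by a multiple of the last term used.

For the upper bound, let $\sigma'$ be the orthogonal splitting for a smooth metric. Its form $\beta'$ satisfies $|\beta'|\le C\varrho^{2-2d}\delta^{-3}$. Along a disc of $T$ write $\tau=\sigma'(I+\phi)$, so that $\dbar\phi=-\beta'$. By the normalization in Lemma \ref{frames}, $\phi$ differs on $|\zeta|=1$ from a uniformly bounded function by negative Laurent modes. The Cauchy-Pompeiu formula gives
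$$|\phi(x_1)|\le C+C\int_{|\zeta|\le1}\frac{|\beta'|}{|\zeta-x_1|}.$$
By (\ref{nontang}) we have $\delta\ge c(\delta(x)+|\zeta-x_1|)$ on the disc, and hence also $\varrho\ge c\varrho(x)$. So
$$|\gamma_{12}|\le C\varrho(x)^{2-2d}\delta(x)^{-2}.$$
Integrating over each shell with the help of (\ref{tube}) gives the upper bound in (\ref{cone}).

It follows that $(p,m)$ is $(1,0)$ for $d<n-1$, is $(1,1)$ for $d=n-1$, and is $((n-1)/d,0)$ for $d>n-1$. Theorem \ref{examples} now follows from Theorem \ref{ranktwo}.

\begin{thebibliography}{HKKP2}
\bibitem[CS]{CS} X.X. Chen and S. Sun, {\it Calabi flow, geodesic rays, and uniqueness of constant scalar curvature K\"ahler metrics}, Ann. of Math. 180 (2014).
\bibitem[CM]{CM} R. Cluckers and D.J. Miller, {\it Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. 156 (2011).
\bibitem[CLR]{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, {\it Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).
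\bibitem[DW]{DW} G. Daskalopoulos and R. Wentworth, {\it Convergence properties of the Yang-Mills flow on K\"ahler surfaces}, J. Reine Angew. Math. 575 (2004).
\bibitem[D1]{D1} S.K. Donaldson, {\it Anti self-dual Yang-Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).
\bibitem[D2]{D2} S.K. Donaldson, {\it Infinite determinants, stable bundles and curvature}, Duke Math. J. 54 (1987).
\bibitem[HKKP1]{HKKP1} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, {\it Semistability, modular lattices, and iterated logarithms}, J. Differential Geom. 123 (2023).
\bibitem[HKKP2]{HKKP2} F. Haiden, L. Katzarkov, M. Kontsevich and P. Pandit, {\it Iterated logarithms and gradient flows}, arXiv:1802.04123.
\bibitem[J1]{J1} A. Jacob, {\it Existence of approximate Hermitian-Einstein structures on semi-stable bundles}, Asian J. Math. 18 (2014).
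\bibitem[J2]{J2} A. Jacob, {\it The Yang-Mills flow and the Atiyah-Bott formula on compact K\"ahler manifolds}, Amer. J. Math. 138 (2016).
\bibitem[Ko]{Ko} J.J. Kohn, {\it Subellipticity of the $\dbar$-Neumann problem on pseudo-convex domains: sufficient conditions}, Acta Math. 142 (1979).
\bibitem[La]{La} S.T. Lam, {\it Semistability and asymptotics of geometric flows}, arXiv:2606.09235.
\bibitem[Na]{Na} A.M. Nadel, {\it Multiplier ideal sheaves and K\"ahler-Einstein metrics of positive scalar curvature}, Ann. of Math. 132 (1990).
\bibitem[Sb]{Sb} B. Sibley, {\it Asymptotics of the Yang-Mills flow for holomorphic vector bundles over K\"ahler manifolds: the canonical structure of the limit}, J. Reine Angew. Math. 706 (2015).
\bibitem[SW]{SW} B. Sibley and R. Wentworth, {\it Analytic cycles, Bott-Chern forms, and singular sets for the Yang-Mills flow on K\"ahler manifolds}, Adv. Math. 279 (2015).
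\bibitem[Si]{Si} C. Simpson, {\it Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization}, J. Amer. Math. Soc. 1 (1988).
\bibitem[UY]{UY} K. Uhlenbeck and S.-T. Yau, {\it On the existence of Hermitian-Yang-Mills connections in stable vector bundles}, Comm. Pure Appl. Math. 39 (1986).
\bibitem[We]{We} B. Weinkove, {\it A complex Frobenius theorem, multiplier ideal sheaves and Hermitian-Einstein metrics on stable bundles}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem[YC]{YC} Y. Yomdin and G. Comte, {\it Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\end{thebibliography}

\end{document}
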